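# Localization of tilted minimal cutsets in first passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract:** We put i.i.d. nonnegative capacities on the edges of $\mathbb Z^d$ and study the infinite cutsets whose capacity cannot be lowered by a finite modification. These are the interfaces of the ground configurations of the disordered Ising ferromagnet. For $d\ge4$ and weak disorder, Bassan, Gilboa and Peled proved that an interface orthogonal to a coordinate axis is localized, and they left the case of tilted interfaces open. We prove localization in every direction, rational or not, that has at least three zero coordinates. In particular, for $d\ge5$ the model has a continuum of ground configurations. Our construction only requires the capacities to be close to a constant in probability: they may vanish, and they need not have any moment.

## 1 Introduction

Kesten [13] proposed minimal cutsets as the higher dimensional counterpart of geodesics in first passage percolation. The counterpart of a doubly infinite geodesic is an infinite cutset that is minimal under all finite modifications. When the capacities are read as coupling constants, such a cutset separates the two signs in a non-constant ground configuration of the disordered ferromagnet. Whether these configurations exist is an old question, see Newman [14] and Wehr [18]. Bassan, Gilboa and Peled [2] showed that they do when $d\ge4$ and the capacities are sufficiently concentrated. Their cutsets stay close to a coordinate hyperplane.

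Can a minimal cutset stay close to a tilted hyperplane? For constant capacities, a horizontal interface is a strict local minimum, and one has to show that it survives a perturbation. A tilted interface is a staircase, and all monotone staircases have the same capacity. Random capacities give each arrangement of the steps an extensive energy that we cannot compute, and they also push each step to wander. We show that tilted interfaces are nevertheless localized when the hyperplane contains three coordinate axes.

Section 2 contains the definitions, the earlier work and our results. In section 3 we define the approximate solutions on which the proof is based. We improve them from one scale to the next in sections 4 and 5. We take the limit in section 6, and we treat finite volumes in section 7.

## 2 Definitions, background and main results

### 2.1 Ground sets and streams

Let $G$ be a distribution on $[0,\infty)$. The nearest neighbor edges of $\mathbb Z^d$ carry independent capacities $t(x,y)=t(y,x)$ with law $G$.

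For $A\subset\mathbb Z^d$, let $\partial A$ be the set of oriented edges $(x,y)$ with $x\in A$ and $y\notin A$. For a finite set $\Lambda$, let $\partial_\Lambda A$ consist of those having an endpoint in $\Lambda$, and put
$$T_\Lambda(A)=\sum_{(x,y)\in\partial_\Lambda A}t(x,y).$$
We call $A$ a *ground set* if $T_\Lambda(A)\le T_\Lambda(A')$ for every finite $\Lambda$ and every $A'$ that agrees with $A$ outside $\Lambda$. Ground sets are the sets of plus spins of the ground configurations of the ferromagnet with couplings $t$. The *trivial* ones are $\emptyset$ and $\mathbb Z^d$.

A *stream* is a real function on oriented edges such that $z(x,y)=-z(y,x)$. Its divergence is $\operatorname{div}z(x)=\sum_{y\sim x}z(x,y)$. A function $u:\mathbb Z^d\to\mathbb R\cup\{-\infty\}$ and a stream $z$ are *compatible* if $|z|\le t$ and
$$z(x,y)=t(x,y)\quad\text{whenever }u(x)>u(y).$$
The next lemma is the easy half of the max-flow min-cut theorem.

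**Lemma 1.** *If $\operatorname{div}z=0$, the flux $\sum_{\partial_\Lambda A}z$ depends only on $A\setminus\Lambda$. If moreover $u$ and $z$ are compatible, then $\{u>s\}$ is a ground set for every $s\in\mathbb R$.*

*Proof.* If $A$ and $A'$ agree outside $\Lambda$, their fluxes differ by $\sum_x(\mathbf 1_A-\mathbf 1_{A'})(x)\operatorname{div}z(x)=0$. The flux of any set $A$ is at most $T_\Lambda(A)$, with equality for $A=\{u>s\}$. ∎

### 2.2 Background on horizontal interfaces

For $d=2$, nontrivial ground sets correspond to bigeodesics. The recent preprint [15] rules these out for atomless laws under a moment condition. In every dimension, Wehr and Wasielak [19] showed, for atomless integrable laws, that a nontrivial ground set cannot be chosen covariantly under all translations. The result closest to ours is the following.

**Theorem 2** (Bassan, Gilboa and Peled [2]). *There is $c>0$ such that the following holds. Let $d\ge4$, and let $G$ be atomless and supported in $[a,b]$, with $a>0$ and $(b-a)/a\le c\sqrt d/\log d$. Then nontrivial ground sets exist almost surely.*

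They also treat Lipschitz images of a Gaussian law that are bounded away from zero. They prove that the horizontal interface imposed by Dobrushin's boundary condition [8] is localized, which yields a sequence of ground sets indexed by the height. Bovier and Külske [3] had earlier proved localization of horizontal interfaces in a disordered solid-on-solid model.

### 2.3 Background on tilted interfaces

For periodic couplings, Caffarelli and de la Llave [5] constructed ground sets within bounded distance of a half-space, in every direction. Chambolle and Thouroude [6] obtained such minimizers in the continuum as level sets of the solution of a cell problem. Both arguments depend on periodicity.

For random couplings, the non-rigorous theory of Huse and Henley [10] and Fisher [9] predicts that an interface which is not pinned by the lattice is rough when $d\le5$. The behavior of tilted interfaces is among the questions left open in [2]. We know of no tilted direction in which localization has been proved for i.i.d. atomless nearest neighbor couplings.

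### 2.4 Main results and idea of the proof

Let $\mathcal D$ be the set of unit vectors of $\mathbb R^d$ with at least three zero coordinates. For $\vec v\in\mathcal D$ we write $\ell(x)=\vec v\cdot x$. We say that $G$ satisfies $(\mathrm W_\delta)$ if
$$G([1-\delta,1+\delta])\ge1-\delta .$$
By scaling, any positive constant could replace $1$. A *factor* is a random field that is a measurable, translation covariant function of the capacities.

**Theorem 3.** *Let $d\ge4$ and $\varepsilon\in(0,1)$. There exist $\delta,c,C>0$ such that the following holds for every $G$ satisfying $(\mathrm W_\delta)$ and every $\vec v\in\mathcal D$. There is a factor $\varphi:\mathbb Z^d\to\mathbb R$ with*
$$\mathbb P[\varphi(0)\ne0]\le\varepsilon,\qquad \mathbb P[|\varphi(0)|>r]\le Ce^{-r^c}\quad(r\ge0),$$
*such that almost surely all the sets*
$$E_s=\{x:\ \vec v\cdot x+\varphi(x)>s\},\qquad s\in\mathbb R,$$
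*are nontrivial ground sets. If $\vec v$ is not a multiple of an integer vector, these sets are pairwise distinct. In particular, for $d\ge5$ there is almost surely a continuum of ground sets.*

Even for horizontal interfaces, this covers laws outside the scope of [2], such as diluted or heavy-tailed ones. On the other hand, the dependence of our $\delta$ on $d$ is much worse than in Theorem 2.

Our second result concerns the tilted Dobrushin boundary condition $H=\{x:\vec v\cdot x>0\}$. For a finite set $\Lambda$, let $A_\Lambda$ minimize $T_\Lambda$ among the sets that agree with $H$ outside $\Lambda$. If $G$ is atomless, $A_\Lambda$ is almost surely unique. Let $\Lambda_n=\{-n,\dots,n\}^d$.

**Theorem 4.** *Let $d\ge4$ and $\varepsilon\in(0,1)$. There exist $\delta,c,C>0$ such that the following holds for every $\vec v\in\mathcal D$ and every atomless $G$ satisfying $(\mathrm W_\delta)$ and $\int t^2\,dG(t)\le2$.*

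*(i) For all $n\ge1$ and $s\in\mathbb R$,*
$$\mathbb E\,\big|\{x\in A_{\Lambda_n}\triangle H:\ s<\vec v\cdot x\le s+1\}\big|\le\varepsilon n^{d-1}.$$

*(ii) For every finite $\Lambda$ and every $r\ge0$,*
$$\mathbb P\big[\exists x\in A_\Lambda\triangle H:\ |\vec v\cdot x|>r\big]\le C|\Lambda|e^{-r^c}.$$

Thus, uniformly in $n$, most sites in the two unit layers next to the hyperplane lie on the prescribed side of the interface. The largest deviation is at most a power of $\log n$.

We prove Theorem 3 by constructing a divergence free stream compatible with $\ell+\varphi$. The function $\ell$ is constant on parallel copies of $\mathbb Z^3$, which we call fibres. We first saturate every edge along which $\ell$ decreases. This leaves a small random divergence, which we carry away through the unused capacity of the fibres. A cube of side $r$ in a fibre contains a net source of order $r^{3/2}$, while its boundary has capacity of order $r^2$. This is the Imry–Ma comparison [12].

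In rare places the sources are too large. There we solve a convex problem that changes the function and the stream together. The repair moves flow from one fibre to another in a way that we do not try to describe. We only use that the construction is translation covariant, so that the remaining divergence is again centered in every fibre. This is why we never have to compare the energies of different staircases.

An induction on scales with sparse bad regions is also the scheme of Imbrie [11], Bricmont and Kupiainen [4], and [3]. The use of level sets follows [6], and dyadic transport is familiar from optimal matching [1]. We handle very large capacities by cutting along the boundary of their clusters, a device used in [17, 7].

### 2.5 More notation and a useful result

We permute the coordinates so that the last three coordinates of $\vec v$ vanish. The *fibre* of $x$ is $x+\{0\}^{d-3}\times\mathbb Z^3$, and a *fibre edge* joins two sites of the same fibre. Distances and diameters are taken in the supremum norm, and $\mathcal N(A,r)$ is the set of sites at distance at most $r$ from $A$. Paths use nearest neighbor steps. Every arbitrary choice below is made by a fixed translation covariant rule.

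A factor has *radius* $R$ if its value at $x$, or on the edges at $x$, depends only on the capacities inside $\mathcal N(x,R)$. Its values at sites that are pairwise more than $2R$ apart are independent.

**Lemma 5.** *Let $f$ be a factor of radius $R$ with $|f|\le M$. Let $X=\sum_xw_xf(x)$ be a finite sum over one fibre, with deterministic weights. Then*
$$\mathbb P[|X-\mathbb EX|\ge s]\le2\exp\Big(-\frac{s^2}{54R^3M^2\sum_xw_x^2}\Big).$$

*Proof.* Split the fibre into its $27R^3$ classes modulo $3R$. By Hoeffding's lemma, the centered sum over class $i$ is subgaussian with variance parameter $\sigma_i^2=M^2\sum_{x\in i}w_x^2$. By Hölder's inequality, $X-\mathbb EX$ is subgaussian with parameter $(\sum_i\sigma_i)^2\le27R^3\sum_i\sigma_i^2$. ∎

## 3 Definition of an approximate solution

Fix $a\in\{-1/4,1/4\}$. Let $z^*$ be the divergence free stream with $z^*(x,x+e_d)=a$ that vanishes in all other directions. The freedom to choose $a$ will only be used in section 7.

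A *scale* is a number $R=h^{100}$, where $h$ is a power of $2$. We put $\kappa=1/(7000d)$.

Consider a function $u$, a stream $z$ and three sets of sites $I,S,B$. Here $I$ is the set where $u$ may differ from $\ell$, the set $S$ carries the remaining sources, and $B$ is the bad set. A fibre edge is *free* if both its endpoints are outside $I$.

We call $(u,z,I,S,B)$ an *$(R,\gamma)$-approximation* if $u-\ell$, $z$, $I$, $S$ and $B$ are factors of radius $R$ with the following properties.

**(A1)** The pair $(u,z)$ is compatible, $u=\ell$ outside $I$, $S\cap I=\emptyset$, and $\{u=-\infty\}\subset B$. On every free edge, $t\ge3/4$ and $|z-z^*|\le\gamma$.

**(A2)** The function $f=\operatorname{div}z$ satisfies $|f|\le R$ and $\mathbb Ef(0)=0$. For $x\notin B$ we have $|f(x)|\le R^{-4/3}\mathbf 1_S(x)$.

**(A3)** For every $x\notin B$:

* (a) every path that starts at $x$ and reaches distance $h$ from $x$ visits $S\cap\mathcal N(x,h)$;
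* (b) any two sites of $S\cap\mathcal N(x,2h)$ in the fibre of $x$ are joined by a path of free edges inside $\mathcal N(x,3h)$.

**(A4)** $\mathbb P[0\in B]\le\exp(-R^\kappa)$.

**Lemma 6.** *For every scale $R\ge4d$ there is $\delta=\delta(d,R)>0$ such that, under $(\mathrm W_\delta)$, an $(R,0)$-approximation exists.*

*Proof.* Take $\delta\le1/4$. Let $I$ be the set of endpoints of the edges with $|t-1|>\delta$. Put $S=\mathbb Z^d\setminus I$ and $B=\mathcal N(I,3h)$. Let $u=-\infty$ on $I$ and $u=\ell$ elsewhere. Define $z$ as follows:

* $z=0$ on the edges inside $I$;
* $z(x,y)=t(x,y)$ if $x\notin I$ and $y\in I$;
* $z(x,y)=z^*(x,y)+t(x,y)\operatorname{sign}(\ell(x)-\ell(y))$ if $x,y\notin I$, where $\operatorname{sign}0=0$.

These fields have radius $3h+1\le R$, and (A1) and (A3) are immediate. The stream is stationary and bounded by $2$, so its divergence is centered and bounded by $4d$. For $x\notin B$ we have $|\operatorname{div}z(x)|\le2d\delta$. Finally, $\mathbb P[0\in B]\le2d\delta(7h)^d$. Hence (A2) and (A4) hold when $\delta$ is small. ∎

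The core of the paper is the following induction step.

**Proposition 7.** *There is $R_*(d)$ such that the following holds for every scale $R\ge R_*(d)$ and every $\gamma\le1/4$. Put $R'=R^{1000d}$ and $\eta=R^{-1/7}$. Given an $(R,\gamma)$-approximation $(u,z,I,S,B)$, there is an $(R',\gamma+2\eta)$-approximation $(u',z',I',S',B')$ such that, for every $x\notin\mathcal N(B,R'/2)$,*
$$u'(x)=u(x),\qquad\mathbf 1_{I'}(x)=\mathbf 1_I(x),\qquad|z'-z|\le\eta\ \text{ on the edges at }x.\tag{1}$$

We prove it in the next two sections, with the parameters
$$N=R^{d+1},\qquad\rho=R^{8d},\qquad h'=R^{10d},\qquad L=R^{990d},\qquad\mu=\tfrac12(R')^{-4/3}.$$
Note that $R'=(h')^{100}$ and that $L$ is a power of $2$. All inequalities between these parameters are meant for $R$ large in terms of $d$ only.

## 4 Averaging the sources

### 4.1 The new sets

Link two sites of $B$ when they are at distance at most $10L$, and call the resulting connected components *clusters*. A cluster is *small* if it has at most $N$ sites. Let $F_1$ be the union of the clusters that are not small.

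Let $\Gamma$ be a small cluster. Start from the cubes $\mathcal N(x,2\rho)$, $x\in\Gamma$. As long as two boxes of the family are at distance at most $\rho$, replace them by the smallest box containing both. The sum of (diameter $+\,\rho$) over the family does not increase, so the final boxes have diameter at most $5N\rho$.

Let $Q$ be the union of the final boxes of all small clusters. Any two of these boxes are more than $\rho$ apart. We define
$$I'=I\cup\bigcup_{\Gamma\text{ small}}\mathcal N(\Gamma,\rho),\qquad S'=S\setminus Q.$$
These two sets are disjoint. Unless we say otherwise, the word *free* still refers to $I$.

Let $\pi(x)$ be a closest site of $S\cap\mathcal N(x,h)$ in the fibre of $x$, and let $\pi(x)=x$ if there is none. Then $\pi$ fixes every site of $S$. Applying (A3a) to a straight path shows that $\pi(x)\in S$ for $x\notin B$. Define $\pi'$ in the same way from $S'$ and $h'$.

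**Lemma 8.** *If $\operatorname{dist}(x,F_1)>5h'$, then (A3a) and (A3b) hold at $x$ for $I'$, $S'$ and $h'$. In particular, $\pi'(x)\in S'$.*

*Proof.* Every $y\in\mathcal N(x,3h')\setminus Q$ is at distance more than $2\rho$ from $B$. Hence (A3) holds at $y$, and $I'$ agrees with $I$ on $\mathcal N(y,3h)$.

The $h$-neighborhoods of the boxes are pairwise non-adjacent and have diameter at most $6N\rho\le h'/3$. A path from $x$ to distance $h'$ therefore visits a site $y\in\mathcal N(x,h'/2)$ outside $\mathcal N(Q,h)$ before it reaches distance $h'$. By (A3a) at $y$, it visits $S\cap\mathcal N(y,h)$, which is contained in $S'$. This proves (a).

Now take two sites of $S'\cap\mathcal N(x,2h')$ in the fibre of $x$, and join them by a shortest path. For each box that this path meets, make a detour through the sites of the fibre at distance one from the box. We get a fibre path $y_0,\dots,y_k$ in $\mathcal N(x,5h'/2)\setminus Q$. By (A3b), the sites $\pi(y_i)$ and $\pi(y_{i+1})$ are joined by a free path in $\mathcal N(y_i,3h)$. That path is also free for $I'$. Since $\pi$ fixes $y_0$ and $y_k$, this proves (b). ∎

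### 4.2 Transport in a full fibre

For $r$ a power of $2$, let $m_r$ be the uniform probability measure on $\{0,\dots,r-1\}^3$. Then $m_{2r}$ is the average of eight translates of $m_r$. Perform each of these translations one coordinate at a time. An edge is then used by at most $r$ starting points per translation. This gives a stream $K_r$ inside $\{0,\dots,2r-1\}^3$ with
$$\operatorname{div}K_r=m_r-m_{2r},\qquad|K_r|\le r^{-2}.$$

Let $f^\circ=f\mathbf 1_{B^c}$. Taking convolutions within each fibre, put
$$g=\sum_{r=1,2,4,\dots,L/2}K_r*f^\circ,\qquad\bar f=m_L*f^\circ .$$
Then $\operatorname{div}g=f^\circ-\bar f$. Let $F_2$ be the set of sites $x$ such that $|\bar f(x)|>2RL^{-3/2}$, or $|g|>R^{-1/5}$ on some edge at $x$. The set of *failures* is $F=F_1\cup F_2$.

**Lemma 9.** $\mathbb P[0\in F]\le\exp(-R^{1/6}/500)$.

*Proof.* Let $k=R^{1/2}$, so that $k(5R)^d\le N$. Suppose that $0\in F_1$. We can then successively choose $x_1=0,x_2,\dots,x_k$ in $B$, each at a distance in $(2R,2R+10L]$ from the set of the previous ones. By independence and (A4),
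$$\mathbb P[0\in F_1]\le\big(k(25L)^de^{-R^\kappa}\big)^k\le e^{-k}.$$

By (A2) and (A4), we have $|f^\circ|\le R^{-4/3}$ and $|\mathbb Ef^\circ(0)|\le Re^{-R^\kappa}$. On a given edge, $K_r*f^\circ$ is a sum of at most $8r^3$ values of $f^\circ$, with weights bounded by $r^{-2}$. The terms with $r\le R$ therefore contribute at most $16R^{-1/3}$ to $|g|$.

For $R<r<L$, the mean of $K_r*f^\circ$ is at most $R^{-1/4}$ in absolute value. Lemma 5 gives
$$\mathbb P\big[|K_r*f^\circ|>2R^{-1/4}\big]\le2\exp(-R^{1/6}/432).$$
There are at most $\log_2L$ such terms, and $16R^{-1/3}+2R^{-1/4}\log_2L\le R^{-1/5}$. In the same way,
$$\mathbb P\big[|\bar f(0)|>2RL^{-3/2}\big]\le2\exp(-R^{5/3}/54).$$
A union bound finishes the proof. ∎

Next, for every $x$, send the amount $\bar f(x)$ from $x$ to $\pi'(x)$ along a shortest path. Add this stream to $g$ and call the result $\hat g$. Then
$$\operatorname{div}\hat g=f^\circ-\hat f,\qquad\text{where }\hat f(y)=\sum_{x:\,\pi'(x)=y}\bar f(x).$$
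We have $(3h')^3\cdot2RL^{-3/2}\le\mu$. Together with Lemma 8, this shows that whenever $\operatorname{dist}(x,F)>L/2$,
$$|\hat f(x)|\le\mu\mathbf 1_{S'}(x),\qquad|\hat g|\le2R^{-1/5}\ \text{ on the edges at }x.\tag{2}$$

### 4.3 Transport through the free edges

The stream $\hat g$ may use edges that are not free, so we reroute it. Call a fibre edge $(x,y)$, oriented in a positive coordinate direction, *retained* if $x,y\notin B$ and $|\hat g(x,y)|\le2R^{-1/5}$. For each retained edge, send the amount $\hat g(x,y)$ from $\pi(x)$ to $\pi(y)$ along a self-avoiding free path in $\mathcal N(x,3h)$. Such a path exists by (A3b).

The sum $w$ of these streams is supported on free edges, and
$$|w|\le3(7h)^3\cdot2R^{-1/5}\le\eta.$$
Put $z_1=z-w$ and $f_1=\operatorname{div}z_1$.

**Lemma 10.** *The pair $(u,z_1)$ is compatible, and $|z_1|+\eta\le t$ on free edges. Moreover $|f_1|\le R+1$, $\mathbb Ef_1(0)=0$, and*
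$$|f_1(y)|\le\mu\mathbf 1_{S'}(y)\qquad\text{if }\operatorname{dist}(y,B)>2h\text{ and }\operatorname{dist}(y,F)>L.\tag{3}$$

*Proof.* The function $u$ takes the same value at the two ends of a free edge. On such an edge, $|z_1|+\eta\le1/4+\gamma+2\eta\le3/4$. This proves the first sentence. The bound on $f_1$ and the value of its mean follow because $w$ is stationary and bounded by $\eta$.

Let $y$ be as in (3). By (2), all fibre edges at the sites of $\mathcal N(y,h)$ are retained. Hence
$$\operatorname{div}w(y)=\sum_{x:\,\pi(x)=y}(f^\circ-\hat f)(x).$$
In $\mathcal N(y,h)$, the function $f^\circ-\hat f$ is supported on $S$, where $\pi$ is the identity. The sum therefore equals $f(y)-\hat f(y)$. Thus $f_1(y)=\hat f(y)$, and (2) applies. ∎

## 5 Repairing the bad clusters

A cluster $\Gamma$ is *repairable* if $\operatorname{dist}(\Gamma,F)>3L$. Such a cluster is small. Fix one, and put
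$$D=\mathcal N(\Gamma,2h),\qquad W=\mathcal N(\Gamma,\rho),\qquad U=\mathcal N(\Gamma,L).$$
The sets $U$ of distinct clusters are more than $8L$ apart, and $B\cap U=\Gamma$. The bound (3) holds on $U\setminus D$. Since $W\cap S'=\emptyset$, we obtain
$$f_1=0\ \text{ on }W\setminus D,\qquad\sum_{x\in D}|f_1(x)|\le N(5h)^d(R+1)\le R^{2d+2}.\tag{4}$$

We want to move the divergence in $D$ to the sites of $S'\cap U$, giving at most $\mu$ to each. The next lemma says that no set leaving $W$ can obstruct this. For $A\subset U$, let $b(A)$ be the number of free edges inside $U$ that have exactly one endpoint in $A$.

**Lemma 11.** *If $A\subset U$ is connected, meets $D$ and is not contained in $W$, then*
$$\eta\,b(A)+\mu|A\cap S'|>R^{2d+2}.$$

*Proof.* We may assume that $b(A)\le R^{2d+3}$. Let $Z$ be the union of $\Gamma$ and of the $3h$-neighborhoods of the endpoints of the edges counted by $b(A)$. Then $|Z|\le R^{3d+3}$.

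The set $A$ contains a path from $D$ to the complement of $W$. For each integer $i$ with $3h\le3hi\le\rho-h$, this path has a site at distance $3hi$ from $\Gamma$. By (A3a), it has a site of $S$ within distance $h$ of that one. Different values of $i$ give different sites, so
$$|A\cap S\cap W|\ge\rho/(4h)>|Z|^2.$$
There are at most $|Z|^2$ sites $y$ for which both lines $y+\mathbb Ze_d$ and $y+\mathbb Ze_{d-1}$ meet $Z$. We can thus fix $y\in A\cap S\cap W$ such that one of these two lines misses $Z$.

Let $\mathcal C$ be the cube of radius $L/2$ around $y$ in its fibre. Starting from $y$, move along that line. Then move along the lines in a second fibre direction that miss $Z$, and then along those in the third. At each of the last two steps, at most $|Z|$ lines are excluded. Hence at least $L^3/2$ sites are connected to $y$ in $\mathcal C\setminus Z$.

Let $x,x'$ be neighbors in $\mathcal C\setminus Z$. By (A3b), a free path joins $\pi(x)$ to $\pi(x')$ inside $\mathcal N(x,3h)\subset U$. It uses no edge counted by $b(A)$. Therefore $\pi(x)\in A$ if and only if $\pi(x')\in A$. Since $\pi(y)=y\in A$, at least $L^3/2$ sites $x\in\mathcal C$ satisfy $\pi(x)\in A\cap S$.

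At most $N(7N\rho)^3\le L^3/4$ of these sites are within distance $h$ of $Q$. The map $\pi$ is at most $(3h)^3$-to-one. Consequently $|A\cap S'|\ge L^3/(108h^3)$, which is larger than $R^{2d+2}/\mu$. ∎

**Lemma 12.** *We can change $u$ in $W$, and $z_1$ on the edges inside $U$, to obtain a compatible pair $(u',z')$ with the following properties.*

1. *The function $u'$ is finite on $U$.*
2. *On the free edges with both endpoints outside $W$, we have $|z'-z_1|\le\eta$.*
3. *On $U$ we have $\operatorname{div}z'=f_1\mathbf 1_{D^c}-\theta$, where $|\theta|\le\mu\mathbf 1_{S'}$.*

*The change can be made by a measurable, translation covariant rule that depends only on the data in $\mathcal N(U,1)$.*

*Proof.* On $\Gamma$, first replace the value $-\infty$ of $u$ by the least finite value of $u$ on $U$, minus one. No inequality between neighboring values changes, so compatibility is preserved. We still write $u$ for the resulting function.

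Orient the edges inside $U$, and write $\nabla\psi(e)=\psi(x)-\psi(y)$ for $e=(x,y)$. If $e$ is free and has both endpoints outside $W$, let $J_e=[z_1(e)-\eta,z_1(e)+\eta]$. Otherwise, let $J_e=[-t(e),t(e)]$. For $\psi\in\mathbb R^U$, define
$$\Phi(\psi)=\sum_e\max_{s\in J_e}\Big[(s-z_1(e))\,\nabla(u+\psi)(e)\Big]+\mu\sum_{x\in S'\cap U}|\psi(x)|+\sum_{x\in D}f_1(x)\psi(x).$$
The term of an edge $e$ is a nonnegative convex function of $\nabla\psi(e)$. By compatibility, it vanishes at $0$. If $e$ is free, then $\nabla u(e)=0$, so this term is positively homogeneous and, by Lemma 10, at least $\eta|\nabla\psi(e)|$.

*Step (i): reduction to functions supported in $W$.* Given $\psi_0$, let $\psi$ minimize $\sum_x|\psi(x)|$ subject to $\Phi(\psi)\le\Phi(\psi_0)$. Let $A$ be a connected component of $\{\psi>0\}$, and subtract a small $\tau>0$ from $\psi$ on $A$. On each edge inside $U$ that leaves $A$, the gradient moves towards zero by $\tau$. The other gradients do not change. So $\Phi$ increases by at most
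$$\tau\Big(\sum_{x\in A\cap D}|f_1(x)|-\eta\,b(A)-\mu|A\cap S'|\Big).$$
By the minimality of $\psi$, this quantity is strictly positive. Hence $A$ meets $D$, and (4) and Lemma 11 give $A\subset W$. The components of $\{\psi<0\}$ are treated in the same way. Thus $\psi$ is supported in $W$.

*Step (ii): existence of a minimizer.* If $\psi$ is supported in $W$, summation by parts and (4) give $\sum_ez_1(e)\nabla\psi(e)=\sum_Df_1\psi$. Therefore
$$\Phi(\psi)=\sum_{e\text{ touching }W}\Big(t(e)\,|\nabla(u+\psi)(e)|-z_1(e)\nabla u(e)\Big),$$
which is bounded below. By step (i), $\Phi$ is bounded below on all of $\mathbb R^U$. It is a polyhedral convex function, so it attains its minimum [16, Section 27]. By step (i) again, it has a minimizer $\psi$ supported in $W$. We put $u'=u+\psi$.

*Step (iii): the stream.* We write $0\in\partial\Phi(\psi)$ and apply the sum rule for subdifferentials [16, Theorem 23.8]. We obtain numbers $z'(e)\in J_e$ that attain the maxima in $\Phi(\psi)$, and a function $\theta$ with $|\theta|\le\mu\mathbf 1_{S'}$, such that
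$$\operatorname{div}(z'-z_1)+\theta+f_1\mathbf 1_D=0\quad\text{on }U.$$
Here $z'=z_1$ on the edges that are not inside $U$. This gives properties 2 and 3.

It remains to check compatibility. If $J_e=[-t(e),t(e)]$, attaining the maximum is exactly the compatibility condition on $e$. On the other edges inside $U$, we have $\nabla u'(e)=0$ and $|z'(e)|\le t(e)$. On the remaining edges nothing has changed.

Finally, the admissible choices of $\psi$, and then of $z'$ inside $U$, form closed convex sets. Taking the elements of least Euclidean norm gives the required rule. ∎

*Proof of Proposition 7.* We apply Lemma 12 simultaneously to all repairable clusters, and we put
$$B'=\mathcal N(F,20NL).$$
A small cluster has diameter at most $10NL$. So $B'$ contains the $2h$-neighborhood of every cluster that is not repairable.

Whether a site lies in a small cluster, and if so in which one, is determined by $B$ within distance $20NL$. The construction composes a bounded number of covariant operations of range $O(NL)$. The new fields are therefore factors of radius $R'$. Property (1) holds by construction, and (A1) follows from Lemmas 10 and 12.

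Let $f'=\operatorname{div}z'$. We have $|f'|\le R+2\le R'$. The function $f'-f_1$ is bounded and is supported on the disjoint sets $U$, which have bounded size. It sums to zero on each of them. Assign each $U$ to its lexicographically first site. Stationarity then gives $\mathbb E[(f'-f_1)(0)]=0$, so $f'$ is centered.

Let $x\notin B'$. If $x$ lies in the set $D$ of a repairable cluster, then $f'(x)=0$. Otherwise (3) applies to $x$, and $|f'(x)|\le2\mu\mathbf 1_{S'}(x)$. This proves (A2).

Property (A3) follows from Lemma 8. Finally, Lemma 9 gives
$$\mathbb P[0\in B']\le(41NL)^d\exp(-R^{1/6}/500)\le\exp(-R^{1/7})=\exp(-(R')^\kappa),$$
which is (A4). ∎

## 6 From approximations to ground sets

**Proposition 13.** *Let $d\ge4$ and $\alpha\in(0,1)$. There exist $\delta,c,C>0$ such that the following holds under $(\mathrm W_\delta)$, for every $\vec v\in\mathcal D$ and for $a=\pm1/4$. There are a real factor $\varphi$ and a divergence free factor stream $z$ that is compatible with $\ell+\varphi$. They satisfy*
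$$\mathbb P[|\varphi(0)|>r]\le Ce^{-r^c}\qquad(r\ge0),\tag{5}$$
$$\mathbb E\big[(1+|\varphi(0)|)^2\,\mathbf 1_{\varphi(0)\ne0}\big]\le\alpha^2,\qquad\mathbb P\big[|z(0,e_d)-a|>\alpha\big]\le\alpha^2.\tag{6}$$

*Proof.* Choose a large scale $R_0=R_0(d,\alpha)$. Put $R_{j+1}=R_j^{1000d}$ and $h_j=R_j^{1/100}$. We require that $\sum_j2R_j^{-1/7}\le\min(\alpha,1/4)$. Lemma 6 and Proposition 7 provide approximations $(u_j,z_j,I_j,S_j,B_j)$ at all the scales $R_j$.

Let $\mathcal J$ be the supremum of the indices $j$ such that $\operatorname{dist}(0,B_j)\le R_{j+1}$, with $\mathcal J=-1$ if there is none. By (A4), for $R_0$ large,
$$\mathbb P[\mathcal J\ge j]\le\sum_{i\ge j}(3R_{i+1})^de^{-R_i^\kappa}\le e^{-R_j^\kappa/2}.\tag{7}$$
So $\mathcal J$ is almost surely finite.

By (1) and stationarity, almost surely each sequence $u_j(x)$ is eventually constant, and $z_j$ converges on every edge. The limits $u$ and $z$ are compatible. Each site eventually lies outside $B_j$. Hence $u$ is finite by (A1), and $\operatorname{div}z=0$ by (A2).

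If $\mathcal J=-1$, then $0$ and $e_d$ lie in no $I_j$. In that case $u(0)=\ell(0)$ and $|z(0,e_d)-a|\le\alpha$.

In general, let $j=\mathcal J+1$. Then $0\notin B_j$, and $u=u_j$ on $\mathcal N(0,h_j)$ by (1). By (A3a), every path from $0$ to distance $h_j$ visits a site where $u=\ell$. So the component of $\{u\ne\ell\}$ containing $0$, if there is one, lies in $\mathcal N(0,h_j-1)$. In particular, all components of $\{u\ne\ell\}$ are finite.

On each component, we truncate $u$ to the interval between the least and the greatest value of $\ell$ on its outer vertex boundary. The truncation is nondecreasing and fixes the boundary values, so it preserves compatibility. Let $\varphi=u-\ell$ after this operation. Then
$$|\varphi(0)|\le\sqrt d\,h_{\mathcal J+1}\mathbf 1_{\mathcal J\ge0}.$$

Recall that $h_{j+1}=R_j^{10d}$. Summing (7) gives (6) when $R_0$ is large. If $\sqrt d\,h_j\le r<\sqrt d\,h_{j+1}$, then
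$$\mathbb P[|\varphi(0)|>r]\le\mathbb P[\mathcal J\ge j]\le\exp\Big(-\tfrac12\big(r/\sqrt d\big)^{\kappa/(10d)}\Big).$$
This gives (5). ∎

*Proof of Theorem 3.* Apply Proposition 13 with $\alpha=\varepsilon$. By Lemma 1, all the sets $E_s$ are ground sets.

The translation by $e_d$ is ergodic and $\mathbb P[\varphi(0)=0]>0$. So almost surely every fibre contains a site where $\varphi=0$. The range of $\ell+\varphi$ therefore contains the group $\ell(\mathbb Z^d)$. This group is unbounded in both directions, so every $E_s$ is nontrivial.

If $\vec v$ is not a multiple of an integer vector, the group is dense, and the sets $E_s$ are pairwise distinct. Such a vector exists in $\mathcal D$ as soon as $d\ge5$. ∎

## 7 Tilted Dobrushin boundary conditions

*Proof of Theorem 4.* Let $\alpha>0$ be small. Let $(\varphi^\pm,z^\pm)$ be given by Proposition 13 for $a=\pm1/4$. We write $u^\pm=\ell+\varphi^\pm$, $u=u^+$, $\varphi=\varphi^+$ and $E_s=\{u>s\}$. The constants $C_d$ below depend only on $d$.

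We begin with (ii). Suppose that $|\varphi|\le r/2$ on $\Lambda$ and on its outer vertex boundary. On that boundary we then have $H\subset E_{-r/2}$. Since $E_{-r/2}$ is a ground set,
$$T_\Lambda(A_\Lambda\cup E_{-r/2})\ge T_\Lambda(E_{-r/2}).$$
The submodularity of $T_\Lambda$ gives $T_\Lambda(A_\Lambda\cap E_{-r/2})\le T_\Lambda(A_\Lambda)$. By uniqueness, $A_\Lambda\subset E_{-r/2}$ in $\Lambda$. In the same way, $E_{r/2}\subset A_\Lambda$ in $\Lambda$. So $A_\Lambda$ agrees with $H$ wherever $|\ell|>r$. Statement (ii) now follows from (5) and a union bound, after changing $c$ and $C$.

We prove (i) in three steps. Write $\Lambda=\Lambda_n$ and $\zeta=z^+-z^-$. The stream $\zeta$ is divergence free and $|\zeta|\le2t$. By (6) and the Cauchy–Schwarz inequality,
$$\mathbb E\,|\zeta(0,e_d)-\tfrac12|\le C_d\alpha.\tag{8}$$

*Step 1: both streams are compatible with $u$.* By stationarity and square integrability,
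$$\sum_{i=1}^d\mathbb E\big[\zeta(0,e_i)(\varphi^\pm(0)-\varphi^\pm(e_i))\big]=\mathbb E[\varphi^\pm(0)\operatorname{div}\zeta(0)]=0.$$
So $\sum_i\zeta(0,e_i)(u^\pm(0)-u^\pm(e_i))$ has the same mean for both signs. By compatibility, each of its terms is nonnegative for $u^+$ and nonpositive for $u^-$. All the terms therefore vanish almost surely. Thus $\zeta(x,y)=0$ whenever $u(x)\ne u(y)$, and $z^-$ is compatible with $u$.

*Step 2: little of $\zeta$ crosses the interface.* Let
$$Y=\sum_{(x,y)\in\partial\Lambda}t(x,y)\,\mathbf 1_{y\in E_0\triangle H},\qquad\tilde E=(E_0\cap\Lambda)\cup(H\setminus\Lambda).$$
By Lemma 1, the sets $A_\Lambda$ and $\tilde E$ have the same flux for each of $z^\pm$. Moreover, $T_\Lambda(A_\Lambda)\le T_\Lambda(\tilde E)$. An edge of $\partial_\Lambda\tilde E$ either lies in $\partial E_0$, where $z^\pm=t$, or is counted in $Y$. Hence
$$\sum_{\partial_\Lambda A_\Lambda}(t-z^\pm)\le\sum_{\partial_\Lambda\tilde E}(t-z^\pm)\le2Y.$$
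Since $|\zeta|\le(t-z^+)+(t-z^-)$, we get
$$\sum_{\partial_\Lambda A_\Lambda}|\zeta|\le4Y.\tag{9}$$

For every $r\ge0$, at most $C_d(r+1)n^{d-2}$ sites of the outer boundary of $\Lambda$ satisfy $|\ell|\le r$. To see this, consider a face orthogonal to $e_i$. If $|v_j|\ge1/(2d)$ for some $j\ne i$, count along the lines parallel to $e_j$. Otherwise $|\ell|\ge n/3$ on the whole face, and the bound is clear.

Now $y\in E_0\triangle H$ requires $\varphi(y)\ne0$ and $|\ell(y)|\le|\varphi(y)|$. By stationarity, (6) and the Cauchy–Schwarz inequality,
$$\mathbb EY\le C_dn^{d-2}\sum_{x\sim0}\mathbb E\big[t(x,0)(1+|\varphi(0)|)\mathbf 1_{\varphi(0)\ne0}\big]\le C_d\alpha n^{d-2}.\tag{10}$$

*Step 3: from flux to volume.* Let $M=\{x\in\Lambda:s<u(x)\le s+1\}$. Let $A$ be either $M\cap(A_\Lambda\setminus E_0)$ or $M\cap(E_0\setminus A_\Lambda)$.

Consider an edge $(x,y)\in\partial A$ with $\zeta(x,y)\ne0$. By step 1, $u(x)=u(y)$. So either this edge separates $A_\Lambda$ from its complement, or $y\notin\Lambda$ and $y\in E_0\triangle H$. With (9), this gives $\sum_{\partial A}|\zeta|\le6Y$.

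For each $j$, the flux of $\zeta$ out of $A\cap\{x_d\le j\}$ is zero. Hence
$$\Big|\sum_{x\in A,\ x_d=j}\zeta(x,x+e_d)\Big|\le6Y.$$
Summing over $-n\le j\le n$, we obtain
$$\tfrac12|A|\le6(2n+1)Y+\sum_{x\in M}\big|\zeta(x,x+e_d)-\tfrac12\big|.$$
Every slab of width one contains at most $C_dn^{d-1}$ sites of $\Lambda$. By stationarity and (8), the last sum therefore has mean at most $C_d\alpha n^{d-1}$. With (10), we conclude that $\mathbb E|A|\le C_d\alpha n^{d-1}$.

A site $x\in A_\Lambda\triangle H$ with $s<\ell(x)\le s+1$ either has $\varphi(x)\ne0$ or lies in one of the two sets $A$. The expected number of such sites is thus at most $C_d\alpha n^{d-1}$. It remains to choose $\alpha$ small enough. ∎

**Remark 14.** The three zero coordinates are used in section 4. Averaging over a fibre cube of side $L$ reduces the sources by a factor of order $L^{-3/2}$, which beats the factor $L$ lost in transporting them. With two zero coordinates these factors balance and the induction fails. We prove nothing for directions with fewer than three zero coordinates, nor for strong disorder.
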